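# Pointwise joint ergodicity of fractional powers of integers and primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c_1,\dots,c_k$ be distinct positive non-integers. We prove that the multiple ergodic averages of bounded functions along $\lfloor n^{c_1}\rfloor,\dots,\lfloor n^{c_k}\rfloor$, and along $\lfloor p_n^{c_1}\rfloor,\dots,\lfloor p_n^{c_k}\rfloor$, converge almost everywhere. In an ergodic system the limit is the product of the integrals. We also treat two commuting transformations, and any number of commuting transformations when the exponents have rational ratios. The main step is a multilinear smoothing estimate with a power saving.

## 1. Introduction

### 1.1 Previous results

Let $p_n$ be the $n$-th prime. We study the averages

$$\frac1N\sum_{n\le N}\prod_{i=1}^k f_i\big(T_i^{\lfloor a_i(n)\rfloor}x\big),\qquad \frac1N\sum_{n\le N}\prod_{i=1}^k f_i\big(T_i^{\lfloor a_i(p_n)\rfloor}x\big).\tag{1.1}$$

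The model case is $a_i(t)=t^{c_i}$ with distinct positive non-integers $c_i$.

Convergence in norm is well understood. Frantzikinakis identified the limit along the integers [F10, F15] and, for one transformation, along the primes [F22]. Koutsogiannis and Tsinas [KT] extended the results along primes to Hardy field functions and commuting transformations.

Much less was known about almost everywhere convergence.

* For $k=1$ it holds along the integers by work of Wierdl; see [BKQW]. Along the primes it was proved for $1<c<4/3$ in [BDDS], and recently for all $c>1$ by Fragkos [Fr].
* For $k\ge2$, Donoso, Koutsogiannis and Sun [DKS] treated sublinear iterates along the integers.
* For exponents near $1$ there are results for patterns built from a single sequence $\lfloor n^c\rfloor$, due to Daskalakis [D], Fornal and Krause [FK], and Mousavi [M].
* For integer polynomials of distinct degrees, the analogous theorem is due to Krause, Mirek and Tao [KMT] in a bilinear case, and to Kosz, Mirek, Peluse, Wan and Wright [KMPWW] in general.

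The case of two fractional powers of integers and one transformation is posed in Frantzikinakis's problem list [F16]. To my knowledge, it was open for every pair of exponents greater than $1$.

### 1.2 New results

A smooth, eventually nonvanishing real function $a$ has *index* $c$ if $a(Nu)/a(N)\to u^c$ as $N\to\infty$, locally uniformly on $(0,\infty)$ and with all derivatives in $u$. Then $|a(N)|=N^{c+o(1)}$. For $c\notin\mathbb Z$, examples include fractional polynomials of degree $c$, the functions $t^c(\log t)^b$, and all Hardy field functions with $\log|a(t)|/\log t\to c$.

Throughout, $a_1,\dots,a_k$ have non-integer indices $0<c_1<\dots<c_k$. The $T_i$ are invertible measure-preserving transformations of a probability space, with invariant $\sigma$-algebras $\mathcal I(T_i)$. We work in either of two settings.

* **(S)** $T_1=\dots=T_k$.
* **(C)** The $T_i$ commute, $k\geq2$, and $a_i(t)=\alpha_it^{c_i}(1+O(t^{-\eta_0}))$ for some $\eta_0>0$. Moreover, either $k=2$ or all ratios $c_i/c_j$ are rational.

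**Theorem 1.** In setting (S) or (C), for all $f_1,\dots,f_k\in L^\infty$, both averages in (1.1) converge almost everywhere to $\prod_i\mathbb E(f_i\mid\mathcal I(T_i))$.

This follows from an estimate that is uniform over all systems. Let $\Lambda$ be the von Mangoldt function.

**Theorem 2.** Assume (S) or (C), and let $w\in\{1,\Lambda\}$. For every $\varepsilon>0$ there are $\kappa,C>0$, depending only on $\varepsilon$ and the $a_i$, with the following property. Let $|f_i|\le1$, let $I\subset[N,2N]$ be an interval, and let $|m|\le N^{c_j-\varepsilon}$. Then replacing $f_j$ by $T_j^mf_j$ changes

$$\frac1N\sum_{n\in I}w(n)\prod_{i=1}^kT_i^{\lfloor a_i(n)\rfloor}f_i$$

by at most $CN^{-\kappa}$ in $L^1$.

Because the saving is a power, Theorem 2 also counts these patterns inside the primes.

**Corollary 3.** Suppose that $c_1>c_k/6$, and put $M=N^{c_k}$. For every $B>0$,

$$\sum_{m\le M}\sum_{n\le N}\Lambda(m)\Lambda(n)\prod_{i=1}^k\Lambda\big(m+\lfloor n^{c_i}\rfloor\big)=MN\big(1+O_B((\log N)^{-B})\big).$$

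In setting (S), the proof uses only classical tools as black boxes. In setting (C), it also uses the Euclidean inequality (4.3), which comes from [HL] and [KMPWW]. This is the only source of the restriction on the exponents in (C). Iterates of equal index, which the norm theorem of [F22] allows, are not treated here.

### 1.3 Method

Taylor expansion and PET induction [B, F10] control (1.1) by uniformity norms at a short scale. Consecutive iterates can be much farther apart than that scale. For this reason, the degree lowering method of Peluse and Prendiville [P, PP] does not apply directly.

The new ingredient is an *induction on bandwidth*. We consider functions that locally equal a pure wave, of possibly very high frequency, times an envelope of limited bandwidth. For very narrow bandwidth, the estimate follows from exponential sums and a continuous inequality. Given the estimate at one bandwidth, we use it to lengthen one side of a short-scale uniformity norm, and then use it again to lower the degree of that norm. This proves the estimate at a slightly larger bandwidth. Finitely many steps cover all functions.

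## 2. Conventions and the main estimate

We write $e(t)=e^{2\pi it}$ and $[K]=\{1,\dots,\lfloor K\rfloor\}$. The symbol $\mathcal C$ denotes complex conjugation. Put $A=c_k+1$.

### 2.1 Asymptotic language

Unless called *fixed*, all objects may depend on $N$, which tends to infinity along some sequence. *Bounded* means $O(1)$ uniformly. A quantity is *large* if its absolute value is at least $N^{-o(1)}$. It is *negligible* if it is $O(N^{-c})$ for a fixed $c>0$. We use three principles freely.

1. A quantity that is not large is negligible along a subsequence. A quantity that is not negligible is large along a subsequence.
2. *Diagonalization.* If $Y_\varepsilon$ is large for every fixed $\varepsilon>0$, then it is large for some $\varepsilon=o(1)$.
3. *Averaging.* Let $Y,Z\ge0$ be bounded. Suppose that "$Y$ large implies $Z$ large" holds for all data obeying certain bounds. For a random family of data obeying those bounds uniformly, $\mathbb EY$ large then implies $\mathbb EZ$ large.

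For the third principle, note that the event $Y\ge\frac12\mathbb EY$ has large probability. Apply the implication to data that nearly minimize $Z$ on this event.

### 2.2 Flows

A *flow* is a probability space $(X,\mu)$ with a jointly measurable, measure-preserving action $x\mapsto x+v$ of $\mathbb R^k$. Write $\tau_vf(x)=f(x+v)$, and let $e_1,\dots,e_k$ be the standard basis.

In setting (C), every flow is *admissible*. In setting (S), a flow is admissible if $x+v$ depends on $v$ only through $\sum_ia_i(N)v_i$. Products of admissible flows are admissible.

The spectral measure of $f$ is defined by $\langle\tau_vf,f\rangle=\int e(\zeta\cdot v)\,d\sigma_f(\zeta)$. We say that $f$ is *$L$-Lipschitz along $e_i$* if $|f(x+te_i)-f(x)|\le L|t|$ for all $x,t$. In that case

$$\int\zeta_i^2\,d\sigma_f\le L^2.\tag{2.1}$$

Let $Q_i(r)$ be the centered Gaussian on $\mathbb Re_i$ with standard deviation $N^{-r}$. For a probability measure $Q$, put $S_Qf=\mathbb E_{q\sim Q}\tau_qf$. Abbreviate $S_{Q_i(r)}$ to $S_{i,r}$. If $f$ is bounded, then $S_{i,r}f$ is $O(N^r)$-Lipschitz along $e_i$.

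Call a bounded function $f$ **$i$-biased** if $\sigma_f\{|\zeta_i|\le N^\varepsilon\}$ is large for every fixed $\varepsilon>0$. Equivalently, $\langle S_{i,\varepsilon}f,f\rangle$ is large for every fixed $\varepsilon>0$. The spectral theorem gives the following fact.

**(2.2)** Let $f$ be bounded, $\varepsilon>0$ fixed, and $|t|\le N^{-\varepsilon}$. Neither $f-S_{i,\varepsilon}f$ nor $f-\tau_{te_i}f$ is $i$-biased along any subsequence.

Put $\gamma_i(u)=a_i(Nu)/a_i(N)$ and $\gamma=(\gamma_1,\dots,\gamma_k)$. For an interval $I\subset[N,2N]$, define

$$C(n)=\int f_0\prod_{i=1}^k\tau_{\gamma_i(n/N)e_i}f_i\,d\mu,\qquad \Phi_w(f_0,\dots,f_k)=\frac1N\sum_{n\in I}w(n)C(n).$$

Write $\Phi=\Phi_1$. The *dual function* in slot $j$ is the bounded function $D$ given by

$$\overline D=\frac1N\sum_{n\in I}w(n)\,\tau_{-\gamma_j(n/N)e_j}\Big(f_0\prod_{i\ne 0,j}\tau_{\gamma_i(n/N)e_i}f_i\Big).\tag{2.3}$$

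Thus $\Phi_w$, with $g$ in slot $j$, equals $\langle g,D\rangle$.

**Theorem 4.** Let $w\in\{1,\Lambda\}$. Let $f_0,\dots,f_k$ be bounded functions on an admissible flow. Suppose that $f_i$ is $N^{A+o(1)}$-Lipschitz along $e_i$ for $i\ge1$. If $\Phi_w(f_0,\dots,f_k)$ is large, then $f_i$ is $i$-biased for every $i\ge1$.

## 3. Box norms

A *direction* is the law $Q$ of the difference of two independent, identically distributed vectors in $\mathbb R^k$. Thus $0\le\widehat Q\le1$. For a list $R=(Q_1,\dots,Q_s)$ of directions, $h\sim R$ means that $h_1,\dots,h_s$ are independent with these laws. We write $Q^s$ for a list of $s$ copies of $Q$. All lists have fixed length. Put

$$\Delta_vf=\tau_vf\cdot\bar f,\qquad \Delta_h=\Delta_{h_1}\cdots\Delta_{h_s},\qquad U(f;R)=\mathbb E_{h\sim R}\int\Delta_hf\,d\mu.$$

The order of the list is irrelevant, and

$$U(f;R,R')=\mathbb E_{h\sim R}U(\Delta_hf;R'),\qquad U(f;Q)=\langle S_Qf,f\rangle=\int\widehat Q\,d\sigma_f\ge\|S_Qf\|_2^2.$$

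For nonempty $R$, it follows that $U(f;R)\ge0$ and $U(f;R)^2\le U(f;R,Q)$. It also follows that $U$ is *monotone*: it does not decrease when a direction $Q$ is replaced by $Q'$ with $\widehat{Q'}\ge\widehat Q$.

The Gowers–Cauchy–Schwarz inequality reads

$$\Big|\mathbb E_{h\sim R}\int\prod_{\omega\in\{0,1\}^s}\mathcal C^{s-|\omega|}\tau_{\omega\cdot h}f_\omega\,d\mu\Big|\le\prod_\omega U(f_\omega;R)^{1/2^s}.\tag{3.1}$$

In particular, $U(\cdot\,;R)^{1/2^s}$ is a translation-invariant seminorm.

Call $b(h,x)$ *split* if it is a product of $1$-bounded functions, each independent of at least one coordinate of $h$. When $s=0$, this means $b=1$. Put $\Sigma h=h_1+\dots+h_s$. If $|f|\le1$, then $\Delta_hf(x)$ is $f(x+\Sigma h)$ times a split function.

For a family $(g_h)$ and independent $h^0,h^1\sim R$, write

$$\Box g=\prod_\omega\mathcal C^{s-|\omega|}g_{h^\omega},\qquad h^\omega=(h_1^{\omega_1},\dots,h_s^{\omega_s}).$$

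For $s\ge1$ and split $b$, applying Cauchy–Schwarz $s$ times gives, at each $x$,

$$|\mathbb E_h\,b(h,x)g_h(x)|^{2^s}\le\mathbb E_{h^0,h^1}\Box g(x).\tag{3.2}$$

We have $\Box(\tau_{\Sigma h}f)=\tau_{\Sigma h^0}\Delta_{h^1-h^0}f$ and $\widehat{Q*Q}\le\widehat Q$. Hence, for $s\geq1$,

$$\Big|\mathbb E_h\int b(h,x)f(x+\Sigma h)\,d\mu\Big|^{2^s}\le U(f;R).\tag{3.3}$$

Part (a) of the next lemma is the dual–difference interchange of [PP].

**Lemma 5.** Let $F$ be bounded, and let $R$ have length $s\ge0$.

(a) Suppose that $F=\mathbb E_zF_z$, where the $F_z$ are bounded. If the $g_h$ are bounded and $\mathbb E_{h\sim R}\langle\Delta_hF,g_h\rangle$ is large, then
$$\mathbb E_{h^0,h^1}\big|\mathbb E_z\langle\Box(\tau_{\Sigma h}F_z),\Box g\rangle\big|$$
is large.

(b) Let $g_h=S_Q\Delta_hF$, and let $R'$ be a nonempty list. If $\mathbb E_{h^0,h^1}U(\Box g;R')$ is large, then $U(F;R,R')$ is large.

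*Proof.* For $s=0$, part (a) is trivial and part (b) follows from the seminorm property. Assume $s\ge1$, and normalize all functions to be $1$-bounded.

For (a), write $\Delta_hF(x)=\mathbb E_zF_z(x+\Sigma h)\,b(h,x)$ with $b$ split. Apply (3.2) for each $(z,x)$, and then Hölder's inequality.

For (b), the hypothesis says that $\mathbb E_{t\sim R'}\mathbb E_{h^0,h^1}\int\Box(\Delta_tg)\,d\mu$ is large. As a function of $h=h^1$, the integrand is $\Delta_tg_h$ times a split function. Let $s'$ be the length of $R'$. Then

$$\Delta_tg_h=\mathbb E_q\Delta_hF_{t,q},\qquad F_{t,q}=\prod_{\omega\in\{0,1\}^{s'}}\mathcal C^{s'-|\omega|}\tau_{\omega\cdot t+q_\omega}F,$$

where the $q_\omega\sim Q$ are independent. By (3.3), $\mathbb E_{t,q}U(F_{t,q};R)$ is large. Expand this quantity and apply (3.1) in $t$, for fixed $h$ and $q$. This bounds it by $\mathbb E_hU(\Delta_hF;R')=U(F;R,R')$. ∎

For a tuple $\mathbf v=(v_1,\dots,v_m)$ of vectors, let $\Pi(\mathbf v,K)$ be the law of $\sum_a(t_a-t_a')v_a$, where the $t_a,t_a'$ are independent and uniform in $[K]$. The next lemma is a form of the concatenation principle of Tao and Ziegler [TZ]. Its proof follows the approach of Kuca and of Kravitz, Kuca and Leng [KKL].

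**Lemma 6.** Fix $\varepsilon>0$, and let $K\ge N^{\varepsilon}$. Let a list $R_u$ and a tuple $\mathbf v_u$, both of fixed length, depend on a random parameter $u$. If $F$ is bounded and $\mathbb E_uU(F;R_u,\Pi(\mathbf v_u,K))$ is large, then so is

$$\mathbb E_{u,u'}U(F;R_u,R_{u'},Q^*),\qquad Q^*=\Pi\big((\mathbf v_u,\mathbf v_{u'}),KN^{-\varepsilon}\big),$$

where $u'$ is an independent copy of $u$.

*Proof.* Assume $|F|\le1$, and put $g_{u,h}=S_{\Pi(\mathbf v_u,K)}\Delta_hF$. The quantity in the hypothesis is $\langle F,\mathbb E_uD_u\rangle$, where

$$D_u(y)=\mathbb E_{h\sim R_u}b_u(h,y-\Sigma h)\,g_{u,h}(y-\Sigma h)$$

and $b_u$ is split. Hence $\mathbb E_{u,u'}\langle D_u,D_{u'}\rangle$ is large.

Expand the inner product and substitute $y=x+\Sigma h+\Sigma h'$. The two $b$-factors together are split in $(h,h')$. By (3.2), $\mathbb E|\langle G,G'\rangle|$ is large, where

$$G=\tau_{\Sigma h'^0}\Delta_{h'^1-h'^0}\Box g_u,\qquad G'=\tau_{\Sigma h^0}\Delta_{h^1-h^0}\Box g_{u'}.$$

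If the lists are empty, this holds without using (3.2).

The function $G$ changes by $O(N^{-\varepsilon})$ under translations in the support of $\Pi(\mathbf v_u,KN^{-\varepsilon})$. The same holds for $G'$ with $u'$. Therefore

$$|\langle G,G'\rangle|\le|\langle S_{Q^*}G,G'\rangle|+O(N^{-\varepsilon})\le U(G;Q^*)^{1/2}+O(N^{-\varepsilon}).$$

Averaging and using monotonicity, we find that $\mathbb E\,U(\Box g_u;R_{u'},Q^*)$ is large. Now apply Lemma 5(b). ∎

## 4. Exponential sums and continuous averages

For every fixed $l\ge0$, all sufficiently large $N$, and all $u_1,\dots,u_k\in[1,2]$,

$$\big|\det(\gamma_i^{(l)}(u_a))_{i,a\le k}\big|\gg\prod_{a<b}|u_a-u_b|.\tag{4.1}$$

Indeed, the quotient of the two sides is the absolute value of a determinant of divided differences. It converges uniformly to the corresponding continuous expression for the functions $(d/du)^lu^{c_i}$. Since $c_i\notin\mathbb Z$, these are nonzero multiples of distinct powers. A nontrivial combination of them has at most $k-1$ positive zeros, counted with multiplicity. So the limit never vanishes.

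**Lemma 7.** Fix $0<\eta<B$. There is $\kappa>0$ such that, for $w\in\{1,\Lambda\}$, all intervals $I\subset[N,2N]$, and all $\xi\in\mathbb R^k$ with $N^\eta\le|\xi|\le N^B$,

$$\sum_{n\in I}w(n)e(\xi\cdot\gamma(n/N))\ll N^{1-\kappa}.$$

*Proof.* Put $\phi=\xi\cdot\gamma$. Letting the points in (4.1) coalesce gives $\sum_{m<k}|\phi^{(l+m)}(u)|\asymp|\xi|$ for each fixed $l$. Fix a small $\varepsilon>0$. After removing a set of measure $O(N^{-\varepsilon/k})$, we can therefore divide $[1,2]$ into $O(1)$ intervals on which $\phi^{(l)}$ is monotone and $N^{-\varepsilon}|\xi|\le|\phi^{(l)}|\ll|\xi|$.

Let $w=1$. If $|\xi|\le N^{0.9}$, take $l=1$ and use the Kusmin–Landau inequality. Otherwise choose $l\ge2$ with $N^{-1.1}\le|\xi|N^{-l}\le N^{-0.1}$. Van der Corput's test [T, Theorem 5.13] states that if $\lambda\le|f^{(l)}|\le h\lambda$ on an interval of length at most $N$, then the sum of $e(f(n))$ over that interval is

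$$\ll h^{2/q}N\lambda^{1/(2q-2)}+N^{1-2/q}\lambda^{-1/(2q-2)},\qquad q=2^{l-1}.$$

Both cases save a power when $\varepsilon$ is small. This argument uses only the smooth convergence $\gamma_i\to u^{c_i}$.

For $w=\Lambda$, use Vaughan's identity with both cutoffs $N^{1/3}$. The type I sums have inner sums $\sum_ne(\phi(mn/N))$ with $m\le N^{2/3}$. The case $w=1$ applies to these, with $N/m$ in place of $N$.

After Cauchy–Schwarz, the type II sums require a power saving, on average, in

$$\sum_ne\big(\phi(m'n/N)-\phi(mn/N)\big).$$

Here $m,m'$ lie in a dyadic range between $N^{1/3}$ and $O(N^{2/3})$. Put $\theta=m'/m$ and $u=mn/N$. The phase equals

$$\sum_i\xi_i(\theta^{c_i}-1)\tilde\gamma_i(u),\qquad \tilde\gamma_i(u)=\frac1{\theta^{c_i}-1}\int_1^\theta u\gamma_i'(su)\,ds.$$

We have $\tilde\gamma_i\to u^{c_i}$ smoothly, uniformly in $\theta$. The pairs with $|\theta-1|\le N^{-\eta/2}$ form a negligible proportion. The case $w=1$ applies to all other pairs. ∎

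The next lemma uses the $TT^*$ method of Stein and Wainger [SW]. Write $\gamma_{<l}=(\gamma_1,\dots,\gamma_{l-1})$.

**Lemma 8.** Let $1\le l\le k$, and let $F,W$ be bounded functions on $\mathbb R$. For $\xi\in\mathbb R^{l-1}$, put

$$Y(t,\xi)=\int_1^2W(u)F(t+\gamma_l(u))\,e(\xi\cdot\gamma_{<l}(u))\,du.$$

(a) If $l\geq2$ and $W$ is the indicator of an interval, then $\int_0^1\sup_{|\xi|\ge\lambda}|Y(t,\xi)|\,dt\ll\lambda^{-c}$ for all $\lambda\geq1$, with a fixed $c>0$.

(b) If $\int_0^1\sup_\xi|Y(t,\xi)|\,dt$ is large, then so is $\sup_{\xi\in\mathbb R^l}\big|\int_1^2W(u)e(\xi\cdot\gamma_{<l+1}(u))\,du\big|$.

*Proof.* (a) Substitute $y=\gamma_l(u)$, and put $\phi=\gamma_{<l}\circ\gamma_l^{-1}$. Then $\phi_i\to y^{\beta_i}$ smoothly, where the numbers $\beta_i=c_i/c_l\in(0,1)$ are distinct. Linearize the supremum by a measurable function $\xi(t)$. Dualize in $t$, and use Cauchy–Schwarz in $t+y$ to remove $F$.

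The square of the left side is then bounded by an integral over $t,t'$ of absolute values of oscillatory integrals over intervals. These have amplitudes bounded in $C^1$ and phases

$$\Theta(y)=(\xi(t)-\xi(t'))\cdot\phi(y)-h\,\xi(t')\cdot\frac{\phi(y+h)-\phi(y)}h,\qquad h=t-t'.$$

For every $h$, the $2(l-1)$ analytic functions

$$y^{\beta_i-1},\qquad \frac{(y+h)^{\beta_i-1}-y^{\beta_i-1}}h$$

are linearly independent. For $h\ne0$, this follows from their singularities at $0$ and $-h$. For $h=0$, interpreted as a limit, it holds because the exponents $\beta_i-1,\beta_i-2$ are all distinct.

Put $Z=|\xi(t)-\xi(t')|+|h||\xi(t')|$. By compactness, there is a fixed $m\ge2$ such that $\sum_{p=1}^m|\Theta^{(p)}(y)|\asymp Z$ and $|\Theta^{(m+1)}(y)|\ll Z$. Van der Corput's lemma bounds the oscillatory integral by $O(Z^{-1/m})=O((|h|\lambda)^{-1/m})$. Integrating in $t,t'$ proves (a).

(b) Choose a large $\delta$, a set $E\subset[0,1]$ of large measure, and a measurable $\xi(t)$ such that $|Y(t,\xi(t))|\ge\delta$ on $E$. Dualizing in $t$ and applying Cauchy–Schwarz in $u$ shows that

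$$\iint_{E^2}\Big|\int_1^2F(t+\gamma_l(u))\overline{F(t'+\gamma_l(u))}\,e\big((\xi(t)-\xi(t'))\cdot\gamma_{<l}(u)\big)\,du\Big|\,dt\,dt'$$

is large. For each value of $t'-t$, apply (a). It follows that $|\xi(t)-\xi(t')|\le N^{o(1)}$ on a subset of $E^2$ of large measure.

By pigeonholing, there is a single $\xi^*$ such that $|\xi(t)-\xi^*|\le\delta/\log N$ on a subset of $E$ of large measure. Hence $\|Y(\cdot,\xi^*)\|_{L^2[0,1]}$ is large. For $l=1$, this last statement is immediate. Truncate $F$ to a bounded interval and apply Plancherel's theorem. ∎

For an interval $J\subset[1,2]$, define the continuous form

$$\Psi_J(f_0,\dots,f_k)=\int_J\int f_0\prod_{i=1}^k\tau_{\gamma_i(u)e_i}f_i\,d\mu\,du.$$

**Proposition 9.** There is a fixed $\eta\in(0,1/2)$ with the following property. Let the $f_i$ be bounded functions on an admissible flow, with $f_i$ being $O(N^\eta)$-Lipschitz along $e_i$ for $i\geq1$. If $\Psi_J$ is large, then $f_i$ is $i$-biased for every $i\geq1$.

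*Proof in setting (S).* Take $\eta$ smaller than every gap $c_{i+1}-c_i$. For $l<i$, translation by $te_l$ equals translation by $t(a_l(N)/a_i(N))e_i$. It therefore changes $f_i$ negligibly when $|t|\le1$.

We claim that for $l=1,\dots,k$, the quantity

$$\int\sup_{\xi\in\mathbb R^{l-1}}\Big|\int_Je(\xi\cdot\gamma_{<l}(u))\prod_{i\ge l}f_i(x+\gamma_i(u)e_i)\,du\Big|\,d\mu(x)\tag{4.2}$$

is large. For $l=1$ this follows from the hypothesis. To pass from $l$ to $l+1$, replace $x$ by $x+te_l$ and average over $t\in[0,1]$. The factors with $i>l$ change negligibly. For each $x$, apply Lemma 8(b) with $F(t)=f_l(x+te_l)$ and $W(u)=1_J(u)\prod_{i>l}f_i(x+\gamma_i(u)e_i)$. The averaging principle proves the claim.

Now take $l=k$ and fix $\varepsilon>0$. By Lemma 8(a), applied along orbits, we may restrict the supremum in (4.2) to $|\xi|\le N^{\varepsilon/2}$. In the variable $y=\gamma_k(u)$, the weight multiplying $f_k$ then has total variation $O(N^{\varepsilon/2})$. So replacing $f_k$ by $S_{k,\varepsilon}f_k$ causes a negligible error. Thus $\|S_{k,\varepsilon}f_k\|_1$ is large, and $f_k$ is $k$-biased.

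Apply this conclusion with $f_k-S_{k,\varepsilon}f_k$ in place of $f_k$. By (2.2), its contribution to $\Psi_J$ is negligible. By diagonalization, we may therefore replace $f_k$ by an $N^{o(1)}$-Lipschitz function and keep $\Psi_J$ large. Divide $J$ into $N^{o(1)}$ sufficiently short intervals. On each one, freeze the value of $u$ in the last factor and absorb that factor into $f_0$. One of the resulting forms is large. Induction on $k$ finishes the proof.

*Proof in setting (C).* Take $\eta<\eta_0$, so that $\gamma_i(u)$ may be replaced by $u^{c_i}$. Suppose that $F_1,\dots,F_k$ are functions on $\mathbb R^k$, that $\lambda\geq2$, and that $\widehat{F_j}$ vanishes on $\{|\zeta_j|<\lambda\}$. We use the inequality

$$\Big\|\int_J\prod_iF_i(\cdot+u^{c_i}e_i)\,du\Big\|_{L^1(\mathbb R^k)}\ll\lambda^{-c}\prod_i\|F_i\|_{L^k(\mathbb R^k)},\tag{4.3}$$

with a fixed $c>0$. It comes from the following two results.

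* For $k=2$, Hsu and Lin [HL, Theorem 1.1] give this bound with a fixed nonnegative smooth cutoff in place of $1_J$. Their theorem applies to every analytic curve satisfying no nontrivial relation $a\phi_1(x_1)+b\phi_2(x_2)=\mathrm{const}$, where each $\phi_i(t)$ is $t$ or $\exp(A_it)$ with $A_i\neq0$. Our curve satisfies no such relation, as one sees by letting $u\to0$.
* For distinct positive integers $n_i$, the real case of [KMPWW, Theorem 6.1] gives, after rescaling, the same bound for $\int_0^1\prod_iF_i(\cdot+t^{n_i}e_i)\,dt$. If $c_i=n_i\nu$, substitute $t=(u/2)^\nu$ and rescale the coordinates.

In both cases it remains to insert a weight $W(u^{c_i})$, where $i\ne j$ and $W$ is a fixed smooth function times the indicator of an interval. Mollify $W$ at scale $\lambda^{-c/2}$, and bound the error by Hölder's inequality. The mollified weight has a Fourier transform of $L^1$ norm $O(\log\lambda)$. Each phase $e(\zeta u^{c_i})$ is absorbed by modulating $F_i$. This proves (4.3), with a smaller $c$.

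Apply (4.3) to $F_{i,x}(v)=\varphi(v)f_i(x+v)$, where $\varphi$ is a fixed smooth cutoff equal to $1$ on a sufficiently big cube. Split $F_{j,x}$ smoothly at $|\zeta_j|\asymp N^\varepsilon$. The high-frequency part contributes negligibly to $\Psi_J$. So the measure with density $\int|\widehat{F_{j,x}}|^2d\mu(x)$ gives large mass to $\{|\zeta_j|\le2N^\varepsilon\}$. This measure is $\sigma_{f_j}*|\widehat\varphi|^2$. Hence $f_j$ is $j$-biased. ∎

## 5. Control by a short-scale box norm

### 5.1 Bandwidth classes

A bounded function $\chi$ is an *$i$-carrier* if there is a measurable *frequency* $\xi\colon X\to\mathbb R$ such that

$$|\xi|\le N^{A+o(1)},\qquad |\chi(x+te_i)-e(\xi(x)t)\chi(x)|\le N^{o(1)}|t|\quad\text{for all }x,t.$$

For fixed $0<r\le A$, let $\mathcal F_i(r)$ be the class of products $\chi g$, where $\chi$ is an $i$-carrier and $g$ is bounded and $N^{r+o(1)}$-Lipschitz along $e_i$.

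These classes increase with $r$. They are closed under conjugation, under all translations $\tau_v$, and under products of a fixed number of members. All their members are $N^{A+o(1)}$-Lipschitz along $e_i$. Conversely, every bounded function with this Lipschitz bound lies in $\mathcal F_i(A)$.

Fix an integer $d\ge(2k+4)A$, and put $r^-=\frac{3d+1}{3d+2}\,r$.

**Proposition 10.** Fix $0<r\le A$ and $j\in[k]$. There is a fixed $s\ge2$ with the following property. If $f_0$ is bounded, $f_i=\chi_ig_i\in\mathcal F_i(r)$ for $i\geq1$, and $\Phi(f_0,\dots,f_k)$ is large, then $U(g_j;Q_j(r^-)^s)$ is large.

### 5.2 A PET lemma

Let $K\le H$ be positive integers. For $W\colon\mathbb Z\times X\to\mathbb C$, write $\langle W\rangle=\mathbb E_{n\in[H]}\int W(n,x)\,d\mu$.

Let $\Gamma_\ell$ be the group of pairs $(t,q)$, acting by $(n,x)\mapsto(n+t,x+q(n))$. Here $t\in\mathbb Z$, and $q$ is an $\mathbb R^k$-valued polynomial of degree less than $\ell$, with $q=0$ when $\ell=0$. Call $t$ the *shift*. For $\ell\ge1$, call the coefficient of $n^{\ell-1}$ in $q$ the *top coefficient*. Both add under composition.

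Fix $d'\ge0$. An *elementary factor* with polynomial $q$ is a function

$$(n,x)\mapsto b(y)e(p_y(n)),\qquad y=x+q(n),$$

where $|b|\le1$ and $p_y$ is a real polynomial of degree at most $d'$, measurable in $y$. Composing with $(t,q')$ gives an elementary factor with polynomial $q(n+t)+q'(n)$.

**Lemma 11.** Given $\ell\geq0$, $M\geq1$ and $d'$, there are $L$ and indices $i_1,\dots,i_L\in[M]$ with the following property. Let $B$ be a product of $M$ elementary factors whose polynomials have degree at most $\ell$ and $n^\ell$-coefficients $\alpha_1,\dots,\alpha_M$. Then, for $|W|\le1$,

$$|\langle WB\rangle|^{2^L}\ll\mathbb E_{h\in[K]^L}\Big|\Big\langle\prod_{\omega\in\{0,1\}^L}\mathcal C^{|\omega|}W\circ\pi_{\omega,h}\Big\rangle\Big|+\frac1K+\frac KH.$$

Here $\pi_{\omega,h}\in\Gamma_\ell$ has shift $\omega\cdot h$, and $\pi_{0,h}$ is the identity. For $\ell\ge1$, the top coefficient of $\pi_{\omega,h}$ is $-\ell\sum_\nu\omega_\nu h_\nu\alpha_{i_\nu}$.

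*Proof.* We use induction on $\ell$. If $\ell=0$, then $B$ has the form $b(x)e(p_x(n))$. Remove $b$ by Cauchy–Schwarz. Then $d'+1$ applications of van der Corput's inequality in $L^2(\mu)$ remove the phase.

Let $\ell\ge1$. Suppose first that all the $\alpha_i$ equal $\alpha$. The map $\psi(n,x)=(n,x-\alpha n^\ell)$ preserves $\langle\cdot\rangle$, and the factors of $B\circ\psi$ have degree at most $\ell-1$. Apply the induction hypothesis to $\langle(W\circ\psi)(B\circ\psi)\rangle$, and then compose with $\psi^{-1}$. Each resulting $(t,q')\in\Gamma_{\ell-1}$ is conjugated to

$$(n,x)\mapsto\big(n+t,\ x+q'(n)+\alpha n^\ell-\alpha(n+t)^\ell\big).$$

This lies in $\Gamma_\ell$ and has top coefficient $-\ell t\alpha$, as required.

In general, use this special case to remove the first factor, treating the others as part of $W$. Each remaining factor is replaced by a fixed number of descendants with the same $n^\ell$-coefficient, since composition with $\Gamma_\ell$ preserves that coefficient. For each value of the differencing variables, use the special case again to remove all descendants of the second factor. Continue through all $M$ factors, and combine the estimates by Hölder's inequality. The shifts and top coefficients add. ∎

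For linear polynomials we use the usual box norm bound. If $g,b_1,\dots,b_L$ are $1$-bounded, then

$$\Big|\mathbb E_{n\in[H]}\int g\prod_{\nu=1}^L\tau_{nv_\nu}b_\nu\,d\mu\Big|^{2^L}\le U\big(g;\Pi(v_1,K),\dots,\Pi(v_L,K)\big)+O(K/H).\tag{5.1}$$

To prove it, translate by $-nv_L$, replace $n$ by $n+t$ with $t$ averaged over $[K]$, and remove $b_L$ by Cauchy–Schwarz. This leaves an average of similar expressions with $L-1$ factors and with $\Delta_qg$, $q\sim\Pi(v_L,K)$, in place of $g$. Then iterate.

### 5.3 Proof of Proposition 10

Normalize all functions to be $1$-bounded. Put $\vartheta=r/(d+\frac23)$. Then $r^-=(d+\frac13)\vartheta$ and $\vartheta\le1/(2k+4)$. Fix $\varepsilon>0$ sufficiently small in terms of $\vartheta,d,k$. Set

$$H=\lfloor N^{1-\vartheta}\rfloor,\qquad K=\lfloor N^{1-\vartheta-\varepsilon}\rfloor.$$

Let $u$ be uniform in $[1,2]\cap\frac1N\mathbb Z$. By hypothesis, $\mathbb E_u|\mathbb E_{n\in[H]}C(Nu+n)|$ is large.

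**Step 1: polynomial approximation.** Take the degree $d$ Taylor polynomial of $n\mapsto\gamma_i(u+n/N)$, and round its leading coefficient to $\beta z_i(u)$, where

$$\beta=\frac1{d!\,N^{d+\vartheta}},\qquad z_i(u)=\lfloor N^\vartheta\gamma_i^{(d)}(u)\rfloor.$$

Call the result $P_i$. On $[H]$, the approximation error is $O(N^{-(d+1)\vartheta})=O(N^{-r-\vartheta/3})$. Hence $P_i(n)$ may replace $\gamma_i(u+n/N)$ inside $g_i$.

For the carrier, put $y_i=x+\gamma_i(u)e_i$. Up to a negligible error,

$$\chi_i(x+\gamma_i(u+n/N)e_i)=\chi_i(y_i)\,e\big(\xi_i(y_i)(\gamma_i(u+n/N)-\gamma_i(u))\big).$$

Expand this phase to a fixed degree $d'>(A+1)/\vartheta$. Up to a negligible error, we obtain

$$C(Nu+n)=\int b(x)e(p_x(n))\prod_{i=1}^kg_i(x+P_i(n)e_i)\,d\mu(x),$$

where $|b|\leq1$ and $\deg p_x\le d'$.

**Step 2: PET.** Translate $x$ by $-P_j(n)e_j$. The integrand becomes $g_j(x)$ times $k$ elementary factors. Their $n^d$-coefficients are

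$$-\beta z_j(u)e_j\quad\text{and}\quad\beta\big(z_i(u)e_i-z_j(u)e_j\big)\quad(i\ne j).\tag{5.2}$$

Apply Lemma 11 with $W(n,x)=g_j(x)$, successively for $\ell=d,d-1,\dots,2$. At each stage, the factors with $\omega\ne0$ form the next product $B$.

We arrive at an expression as on the left of (5.1). Up to sign, each $v_\nu$ is a combination of the vectors (5.2). The coefficients are homogeneous polynomials of degree $d-1$ in the differencing variables. These polynomials have nonnegative integer coefficients, are not all zero, and do not depend on $u$.

By pigeonholing, fix values of all differencing variables in $[KN^{-\varepsilon},K]$ for which the average over $u$ remains large. Then

$$v_\nu(u)=\beta\sum_iw_{\nu i}z_i(u)e_i,\qquad |w_{\nu j}|=K^{d-1}N^{O(\varepsilon)},$$

with $w_{\nu i}$ independent of $u$. There is no cancellation in $w_{\nu j}$, because all vectors (5.2) have the same $e_j$-coordinate. By (5.1),

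$$\mathbb E_uU\big(g_j;\Pi(v_1(u),K),\dots,\Pi(v_L(u),K)\big)\quad\text{is large.}\tag{5.3}$$

**Step 3: isolating the direction $e_j$.** Let $m$ be the least power of two with $m\ge k$, and let $u_1,\dots,u_m$ be independent copies of $u$. Fix $\nu$, and put

$$Q^*=\Pi\big((v_\nu(u_1),\dots,v_\nu(u_m)),\,KN^{-\varepsilon\log_2m}\big).$$

We claim that, outside an event of negligible probability, every bounded $G$ that is $N^{r+o(1)}$-Lipschitz along $e_j$ satisfies

$$U(G;Q^*)\ll U(G;Q_j(r^-))+N^{-\varepsilon}.\tag{5.4}$$

We may assume that the $u_a$ are $N^{-\varepsilon}$-separated. By (4.1), the integer matrix $(z_i(u_a))_{i,a\le k}$ has determinant of size $N^{k\vartheta+O(\varepsilon)}$. Its cofactors give integers $C_a=O(N^{(k-1)\vartheta})$ such that

$$\sum_{a\le k}C_av_\nu(u_a)=\rho e_j,\qquad |\rho|=K^{-1}N^{(k-1)\vartheta-d\vartheta+O(\varepsilon)}.$$

Suppose that $\widehat{Q^*}(\zeta)\ge N^{-\varepsilon}$ and $|\zeta_j|\le N^{r+\varepsilon}$. The Fejér kernel bound shows that each $\zeta\cdot v_\nu(u_a)$ is within $N^{O(\varepsilon)}/K$ of an integer. So $\rho\zeta_j$ is within $N^{(k-1)\vartheta+O(\varepsilon)}/K$ of an integer. That integer is zero, since

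$$|\rho\zeta_j|\le N^{(k+1)\vartheta-1+O(\varepsilon)}=o(1).$$

Therefore $|\zeta_j|\le N^{d\vartheta+O(\varepsilon)}\le N^{r^-}$, and $\widehat{Q_j(r^-)}(\zeta)\gg1$. By (2.1), the frequencies with $|\zeta_j|>N^{r+\varepsilon}$ have $\sigma_G$-mass $O(N^{-\varepsilon})$. This proves (5.4).

**Step 4: concatenation.** We show by induction on $L$ that (5.3), for any $G$ as in Step 3 in place of $g_j$, implies that $U(G;Q_j(r^-)^{s_L})$ is large for a fixed $s_L$. The class of such $G$ is closed under every $\Delta_v$.

Let $R_u$ be the list of the first $L-1$ directions in (5.3). Apply Lemma 6 a total of $\log_2m$ times, and then apply (5.4). We find that

$$\mathbb E_{u_1,\dots,u_m}U\big(G;R_{u_1},\dots,R_{u_m},Q_j(r^-)\big)$$

is large. If $L=1$, we are done. Otherwise, apply the induction hypothesis in the variable $u_1$ to the functions $\Delta_hG$, where $h$ is drawn from all directions outside $R_{u_1}$. By the averaging principle, this replaces $R_{u_1}$ by copies of $Q_j(r^-)$. Repeat for $u_2,\dots,u_m$.

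This proves the proposition, since we may always increase $s$. ∎

## 6. Induction on bandwidth

For fixed $r_1,\dots,r_k\in(0,A]$, consider the following statement.

> $\mathsf P(r_1,\dots,r_k)$: On every admissible flow and for every interval $I\subset[N,2N]$, if $f_0$ is bounded, $f_i\in\mathcal F_i(r_i)$ for $i\geq1$, and $\Phi(f_0,\dots,f_k)$ is large, then $f_i$ is $i$-biased for every $i\ge1$.

**Proposition 12.** There is a fixed $r_0>0$ such that $\mathsf P(r_0,\dots,r_0)$ holds.

*Proof.* Take $\eta$ from Proposition 9. Take $\kappa$ from Lemma 7 for the range $N^{\eta/2}\le|\xi|\le N^{A+1}$. Put $r_0=\frac14\min(\eta,\kappa)$ and $f_i^\flat=S_{i,\eta}f_i$. For $|t|\ll N^{-2r_0}$, up to negligible errors,

$$f_i(y+te_i)=e(\xi_i(y)t)f_i(y),\qquad f_i^\flat(y+te_i)=\theta(\xi_i(y))\,e(\xi_i(y)t)f_i(y),$$

where $\theta(\xi)=\exp(-2\pi^2\xi^2N^{-2\eta})$.

Divide $I$ into $O(N^{2r_0})$ intervals of length at most $N^{1-2r_0}$. Fix one interval and a point $x$. Up to a negligible error, the integrands of $\Phi(f_0,f_1,\dots,f_k)$ and $\Phi(f_0,f_1^\flat,\dots,f_k^\flat)$ differ by a bounded constant times

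$$\Big(1-\prod_i\theta(\xi_i)\Big)e(\xi\cdot\gamma(n/N)),$$

where $\xi$ does not depend on $n$. If $|\xi|\le N^{\eta/2}$, the first factor is negligible. Otherwise, the sum over the interval is $O(N^{1-\kappa})$. So the two forms differ negligibly.

The second form is a Riemann sum for $\Psi_{I/N}(f_0,f_1^\flat,\dots,f_k^\flat)$, with error $O(N^{\eta-1})$. By Proposition 9, each $f_i^\flat$ is $i$-biased. Hence so is each $f_i$. ∎

**Proposition 13.** Suppose that $r:=r_j=\max_ir_i$. If $\mathsf P(r_1,\dots,r_j^-,\dots,r_k)$ holds, then $\mathsf P(r_1,\dots,r_k)$ holds.

*Proof.* Let the $f_i$ satisfy the hypotheses of $\mathsf P(r_1,\dots,r_k)$. Let $D$ be the dual function in slot $j$.

**Claim.** Let $F=\int\tau_{te_j}D\,d\nu(t)$, where $\nu$ is a signed measure of bounded total variation. If $F$ is $N^{A+o(1)}$-Lipschitz along $e_j$ and $\langle f_j,F\rangle$ is large, then $F$ is $j$-biased.

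We first deduce the proposition from the claim. Choose a Gaussian smoothing $S$ along $e_j$, at scale $N^{-A-o(1)}$, such that $\langle f_j,SD\rangle=\langle Sf_j,D\rangle$ is large. By the claim, $SD$ is $j$-biased, and hence so is $D$. Thus $\langle S_{j,r^-}D,D\rangle$ is large. This is the form $\Phi$ with a member of $\mathcal F_j(r^-)$ in slot $j$. The induction hypothesis shows that $f_i$ is $i$-biased for $i\ne j$.

Suppose that $f_j$ is not $j$-biased. Then $\|S_{j,\varepsilon}f_j\|_2$ is negligible along a subsequence, for some fixed $\varepsilon>0$. Along this subsequence, the claim applies to $F=(1-S_{j,\varepsilon})SD$. This contradicts (2.2).

It remains to prove the claim. We identify $\mathbb Re_j$ with $\mathbb R$, and write $x+t$ for $x+te_j$. Let $Q=Q_j(r^-)$. The induction hypothesis will be used in the following form.

**(∗)** Let $R$ be a list of directions, and let $g_h\in\mathcal F_j(r^-)$ uniformly in $h$. If $\mathbb E_{h\sim R}\langle\Delta_hF,g_h\rangle$ is large, then $\mathbb E_{h^0,h^1}U(\Box g;Q_j(\varepsilon))$ is large for every fixed $\varepsilon>0$.

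To prove (∗), use (2.3) to write $F$ as an average over $z=(t,n)$, and apply Lemma 5(a). For fixed $t,h^0,h^1$, the resulting average over $n$ is a bounded multiple of the conjugate of a form $\Phi$. This form has $\Box g\in\mathcal F_j(r^-)$ in slot $j$. In each other slot $i$, it has a product of translates of $f_i$ and $\bar f_i$. The induction hypothesis and the averaging principle give (∗). The same proof works if the $g_h$ are defined on an admissible extension of $X$.

**Step 1: $U(F;Q^s)$ is large for some fixed $s\geq2$.** Write $f_j=\chi g$, so that $\langle g,F\bar\chi\rangle$ is large. Since $g$ is $N^{r+o(1)}$-Lipschitz, there is a Gaussian smoothing $S'$ at scale $N^{-r-o(1)}$ for which $\|S'(F\bar\chi)\|_2$ is large. Put $g'=S'S'(F\bar\chi)$. Then $\chi g'\in\mathcal F_j(r)$, and $\langle\chi g',F\rangle$ is large.

Hence $\langle\chi g',\tau_tD\rangle$ is large for some $t$. Since $\tau_tD$ is the dual function of the translates $\tau_tf_i$, Proposition 10 shows that $U(g';Q^s)$ is large. By the seminorm property, $U(F\bar\chi;Q^s)$ is large.

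For $h\sim Q^s$, we have $\chi(x+\Sigma h)=\chi(x)\prod_\nu e(\xi(x)h_\nu)$ up to an error of negligible mean. Since $s\ge2$, the right side is a bounded multiple of a split function. So (3.3) shows that $U(F;Q^s)$ is large.

**Step 2: lengthening one side.** Suppose that $U(F;Q^s)$ is large, where $s\ge1$. Apply (∗) with $R=Q^{s-1}$ and $g_h=S_Q\Delta_hF$. Then apply Lemma 5(b). We obtain that

$$U(F;Q^{s-1},Q_j(\varepsilon))\quad\text{is large for every fixed }\varepsilon>0.\tag{6.1}$$

This step works equally for any Gaussian $Q$ of standard deviation $N^{-r^--o(1)}$. If $s=1$, then (6.1) is the claim. For $s\ge2$, the next two steps lower $s$ by one.

**Step 3: finding carriers.** Put $R=Q^{s-2}$. By (6.1) and diagonalization, the spectral measure of $\Delta_q\Delta_hF$, averaged over $q\sim Q$ and $h\sim R$, gives large mass to $\{|\zeta_j|\le N^{o(1)}\}$. We may therefore choose a large $\rho\le1/4$ such that, with $\psi(t)=\max(0,1-|t|/\rho)$,

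$$\mathbb E_{h,q}\int\Big|\int\psi(t)^2\,\Delta_q\Delta_hF(x+t)\,dt\Big|^2d\mu(x)$$

is large. Replacing $\psi(t)^2$ by $\psi(t)\psi(t+q)$ causes a negligible error.

Let $m_{h,x}$ be the measure on $\mathbb R$ whose density is the squared modulus of the Fourier transform of $t\mapsto\psi(t)\Delta_hF(x+t)$. After the replacement, the last display equals

$$\mathbb E_h\int\iint\widehat Q(\zeta-\zeta')\,dm_{h,x}(\zeta)\,dm_{h,x}(\zeta')\,d\mu(x).$$

Each $m_{h,x}$ has bounded mass and second moment at most $N^{2A+o(1)}$. Hence there is a measurable choice $\zeta_h(x)$, with $|\zeta_h(x)|\le N^{A+o(1)}$, such that

$$\mathbb E_h\iint\widehat Q(\zeta-\zeta_h(x))\,dm_{h,x}(\zeta)\,d\mu(x)\quad\text{is large.}\tag{6.2}$$

Extend the flow to $X\times\mathbb R/\mathbb Z$, letting $v$ rotate the circle by $\sum_iv_ia_i(N)/a_j(N)$. This extension is admissible, and $e_j$ rotates the circle at unit speed. For $z\in[-\frac12,\frac12)$, define

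$$\chi_h(x,z)=\psi(z)\,e\big(z\,\zeta_h(x-z)\big).$$

This is a $j$-carrier with frequency $\xi_h(x,z)=\zeta_h(x-z)$. Indeed, $x-z$ is constant along the $e_j$-flow until $z$ wraps around, and $\psi$ is $\rho^{-1}$-Lipschitz and vanishes at the wrapping point.

Substituting $x\mapsto x+z$ shows that $\mathbb E_hU(\bar\chi_h\Delta_hF;Q)$ equals the quantity in (6.2), up to a negligible error. It is therefore large. From now on, $x$ denotes a point of the extension.

**Step 4: lowering the degree.** Put $g_h=\chi_hS_Q(\bar\chi_h\Delta_hF)\in\mathcal F_j(r^-)$. By Step 3, $\mathbb E_h\langle\Delta_hF,g_h\rangle$ is large. By (∗), the number $\delta=\mathbb E_{h^0,h^1}U(\Box g;Q)$ is large.

Put $L=N^{r^-}$ and $\Xi=\sum_\omega(-1)^{s-|\omega|}\xi_{h^\omega}$, where $\omega\in\{0,1\}^{s-2}$. Then

$$\Box g(x+t)=e(\Xi(x)t)\,\Box g(x)+O(L|t|).$$

Let $Q'$ be the Gaussian of standard deviation $\delta/(L\log N)$. Monotonicity gives

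$$\delta\le\mathbb E\,U(\Box g;Q')=\mathbb E\int\widehat{Q'}(\Xi(x))\,|\Box g(x)|^2\,d\mu+O(\delta/\log N).$$

Thus, on a set of $(h^0,h^1,x)$ of large measure, we have both $|\Xi(x)|\le LN^{o(1)}$ and $|g_{h^1}(x)|\ge N^{-o(1)}$.

Up to a negligible error,

$$g_h(x)=|\chi_h(x)|^2\,\mathbb E_{q\sim Q}\,e(-\xi_h(x)q)\,\Delta_hF(x+q).$$

The last average is $O(1/L)$-Lipschitz as a function of the frequency. Write $h=h^1$ and $\xi_h(x)=\Xi(x)+\theta(h,x)$. For fixed $h^0$, the function $\theta$ is a sum of terms, each independent of some coordinate of $h$.

Pigeonhole the value of $\Xi(x)$ into $N^{o(1)}$ sufficiently short intervals, and fix a suitable $h^0$. We obtain a constant $\zeta_0$, with $|\zeta_0|\le LN^{o(1)}$, such that

$$\mathbb E_h\int\Big|\mathbb E_{q\sim Q}\,e\big(-(\zeta_0+\theta(h,x))q\big)\,\Delta_hF(x+q)\Big|^2d\mu(x)\quad\text{is large.}\tag{6.3}$$

If $s>2$, expand the square. For fixed $q,q'$, the phase is split. By (3.3), $U(F;R,Q*Q)$ is large. Hence $U(F;Q^{s-1})$ is large, and we return to Step 2 with $s-1$ in place of $s$.

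If $s=2$, then $\theta=0$. In this case (6.3) says that $\sigma_F$ gives large mass to $\{|\zeta_j|\le LN^{o(1)}\}$. So $U(F;Q'')$ is large for a Gaussian $Q''$ of standard deviation $N^{-r^--o(1)}$. Step 2 with $s=1$ now proves the claim. ∎

## 7. Proofs of the main results

### Proof of Theorem 4

Start from $(A,\dots,A)$, and repeatedly replace a largest coordinate $r$ by $r^-$. After finitely many steps, all coordinates are at most $r_0$. Propositions 12 and 13 therefore give $\mathsf P(A,\dots,A)$. This is the case $w=1$.

Now suppose that $\Phi_\Lambda$ is large. By Cauchy–Schwarz, $\frac1N\sum_{n\in I}|C(n)|^2$ is large. This is the unweighted form for the functions $f_i\otimes\bar f_i$ on $X\times X$, so each $f_i\otimes\bar f_i$ is $i$-biased. Its spectral measure is the image of $\sigma_{f_i}\times\sigma_{f_i}$ under subtraction. Diagonalization, pigeonholing and (2.1) give the following.

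**(7.1)** If $\Phi_\Lambda$ is large, then for each $i\ge1$ there is $\xi_i$, with $|\xi_i|\le N^{A+o(1)}$, such that $\sigma_{f_i}\{|\zeta_i-\xi_i|\le1\}$ is large.

Fix $j$, and let $i\ne j$. Let $D$ be the dual function of $\Phi_\Lambda$ in slot $i$. For a suitable Gaussian smoothing $S$ along $e_i$ at scale $N^{-A-o(1)}$, the number $\langle S^2D,D\rangle=\|SD\|_2^2$ is large. Apply (7.1) with $S^2D$ in slot $i$. It follows that $\sigma_D\{|\zeta_i-\xi_i|\le1\}$ is large for some $|\xi_i|\le N^{A+o(1)}$.

With $t$ a standard Gaussian variable, put $f_i'=\mathbb E_t\,e(-\xi_it)\tau_{te_i}D$. Then $\langle f_i',D\rangle$ is large, and

$$f_i'(x+te_i)=e(\xi_it)f_i'(x)+O(|t|).$$

In particular, $f_i'$ is $N^{A+o(1)}$-Lipschitz along $e_i$. Replace $f_i$ by $f_i'$, and do this successively for all $i\ne j$.

Divide $I$ into $N^{o(1)}$ sufficiently short intervals. For one of them, $I'$, the norm

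$$\Big\|\frac1N\sum_{n\in I'}\Lambda(n)\,e\Big(\sum_{i\ne j}\xi_i\gamma_i(n/N)\Big)\tau_{\gamma_j(n/N)e_j}f_j\Big\|_2$$

is large. Apply the spectral theorem, and fix $\varepsilon>0$. By Lemma 7, the frequencies $N^\varepsilon\le|\zeta_j|\le N^{A+1}$ contribute negligibly. By (2.1), so do the frequencies $|\zeta_j|>N^{A+1}$. Hence $f_j$ is $j$-biased. ∎

### Proof of Theorem 2

Suppose that the theorem fails. Then there is a sequence of counterexamples for which the $L^1$ difference $\delta$ is large. Rename $f_j-T_j^mf_j$ as $f_j$, and choose $|f_0|\le1$ realizing the $L^1$ norm.

In setting (S), use the suspension flow

$$(x,y)\mapsto(T^{\lfloor y+t\rfloor}x,\{y+t\})$$

on $X\times[0,1)$, and let $v\in\mathbb R^k$ act by the time $t=\sum_ia_i(N)v_i$. In setting (C), use the analogous suspension on $X\times[0,1)^k$, with times $a_i(N)v_i$. These flows are admissible.

Lift $f_1,\dots,f_k$ as functions of $x$ alone. Lift $f_0$ and restrict it to the set where every coordinate of $y$ lies in $[0,\rho]$, with $\rho=\delta/\log^2N$.

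By Lemma 7 and the Erdős–Turán inequality, the proportion of $n\in[N,2N]$ with $\{a_i(n)\}\ge1-\rho$ for some $i$ is $O(\rho)$ plus a negligible quantity. For all other $n$, the suspension reproduces the iterates $\lfloor a_i(n)\rfloor$ exactly. Thus $|\Phi_w|\gg\rho^k\delta$, which is large.

Replace each lifted $f_i$, $i\geq1$, by $S_{i,A}f_i$. This changes it by $O(|a_i(N)|N^{-A})$ in $L^1$, which is negligible. By Theorem 4, $S_{j,A}f_j$ is $j$-biased. But this function has the form $g-\tau_{te_j}g$, where $g$ is bounded and $|t|=|m/a_j(N)|\le N^{-\varepsilon+o(1)}$. This contradicts (2.2). ∎

### Proof of Theorem 1

For $w\in\{1,\Lambda\}$, put

$$A_N(f_1,\dots,f_k)=\frac1N\sum_{n\le N}w(n)\prod_iT_i^{\lfloor a_i(n)\rfloor}f_i.$$

By the prime number theorem, it suffices to show that $A_N$ converges almost everywhere to the stated limit.

**Coboundaries.** Suppose that $f_j=g-T_jg$ with $g$ bounded. Theorem 2 and a dyadic decomposition give $\|A_N\|_1\ll N^{-\kappa}$ for some $\kappa\in(0,1)$. Hence $A_{N_l}\to0$ almost everywhere along $N_l=\lfloor l^{2/\kappa}\rfloor$. Since $N_{l+1}/N_l\to1$, we have $\sum_{N_l<n\le N_{l+1}}w(n)=o(N_l)$. Therefore $A_N\to0$ almost everywhere.

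**A bound for single averages.** Let $a$ have non-integer index $c>0$, and let $f\ge0$ be bounded. We claim that, almost everywhere,

$$\limsup_{N\to\infty}\frac1N\sum_{n\le N}w(n)T^{\lfloor a(n)\rfloor}f\ll_a\mathbb E(f\mid\mathcal I(T)).\tag{7.2}$$

It suffices to treat the blocks $N<n\le2N$, with $N$ a power of two. Put $\varepsilon=\frac13\min(c,1)$ and $L=\lfloor N^{c-\varepsilon}\rfloor$. By Theorem 2 with $k=1$, replacing $f$ by $\mathbb E_{m\in[L]}T^mf$ causes errors that are summable in $L^1$. These errors tend to zero almost everywhere.

The new block average is $\sum_zK_N(z)T^zf$, where $K_N\geq0$ is supported on $|z|\ll|a(N)|$. The integers $n$ contributing to a given $z$ lie in an interval of length $O(LN/|a(N)|)$, and $LN/|a(N)|=N^{1-\varepsilon+o(1)}$. Hence $K_N(z)\ll1/|a(N)|$; for $w=\Lambda$ this uses the Brun–Titchmarsh inequality. Birkhoff's theorem now gives (7.2).

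**Conclusion.** Put $f_j^*=\mathbb E(f_j\mid\mathcal I(T_j))$, and write

$$f_j-f_j^*=\big(f_j-\mathbb E_{m\in[M]}T_j^mf_j\big)+\big(\mathbb E_{m\in[M]}T_j^mf_j-f_j^*\big).$$

The first bracket is the coboundary of a bounded function. The second tends to zero in $L^1$ as $M\to\infty$. By the coboundary case and (7.2), every average with $f_j-f_j^*$ in slot $j$ and bounded functions elsewhere tends to zero almost everywhere.

Telescoping gives $A_N(f_1,\dots,f_k)-A_N(f_1^*,\dots,f_k^*)\to0$ almost everywhere. The last average equals $\big(\frac1N\sum_{n\le N}w(n)\big)\prod_if_i^*$, which tends to $\prod_if_i^*$. ∎

### Proof of Corollary 3

Fix a small $\varepsilon>0$, and put $L=\lfloor M^{1/6+\varepsilon}\rfloor$. The terms with $n\le N^{1-\varepsilon}$ contribute a negligible proportion of $MN$. Every remaining dyadic scale $N'$ satisfies $L\le(N')^{c_1-\varepsilon}$, because $c_1>c_k/6$.

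Apply Theorem 2 to the rotation of $\mathbb Z/M'\mathbb Z$, where $M'=\lceil4M\rceil$, with the functions $\Lambda/\log M'$. It allows us to replace each of the $k$ factors $\Lambda(m+\lfloor n^{c_i}\rfloor)$ by its average over $L$ consecutive shifts. The power saving absorbs all logarithmic losses.

The prime number theorem in almost all short intervals, which follows from Huxley's zero-density estimate (see [SV]), gives

$$\sum_{m\le2M}\big|\mathbb E_{l\in[L]}\Lambda(m+l)-1\big|^2\ll_{B'}M(\log M)^{-B'}$$

for every $B'>0$. So each averaged factor may be replaced by $1$. The prime number theorem, applied in $m$ and in $n$, finishes the proof. ∎
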